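\documentclass{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\R}{\mathcal R}
\newcommand{\wt}{\widetilde}
\newcommand{\od}{\overline\delta}

\begin{document}

\title{Higman embeddings and relative hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finitely generated recursively presented group $H$ is the intersection of a descending chain of peripheral subgroups of a finitely presented group $G$, and that the Dehn function of $G$ relative to $H$ can be made at most $n^{2+\varepsilon}$. Every subgroup of $G$ that is not conjugate into $H$ is cyclic, dihedral, or acylindrically hyperbolic. In particular, Higman's theorem holds within the class of groups without Baumslag--Solitar subgroups, and such a group can have a finite $2$-dimensional classifying space and unsolvable word problem.
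\end{abstract}

\maketitle

\section{Introduction}

The combination theorems of Dahmani \cite{Dah} and Osin \cite{Os} show that relative hyperbolicity survives suitable amalgamated products and HNN-extensions, and \cite{Os,BMP} bound the resulting relative Dehn functions. Such theorems allow one to enlarge a group while adding only negative curvature to it. Higman's theorem \cite{Hig} enlarges a group for another purpose: it embeds every finitely generated recursively presented group in a finitely presented one. In this paper we do both at once.

Higman embeddings are known that preserve solvability of the word problem \cite{Cl}, control distortion \cite{Ol} or the Dehn function \cite{BORS}, preserve asphericity \cite{Sap}, or have malnormal image \cite{Wag}. These constructions transport information by commutation or Baumslag--Solitar relations, which are foreign to hyperbolic geometry. To our knowledge, it has not been known whether a finitely generated recursively presented group without $\Z^2$ always embeds in a finitely presented group without $\Z^2$.

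Let us recall the terminology of \cite{RHG}. A \emph{finite relative presentation} of a group $G$ with respect to a subgroup $H$ describes $G$ as the quotient of $H*F(\mathcal X)$ by finitely many relators, where $\mathcal X$ is finite.

\begin{defn}
The \emph{relative Dehn function} of such a presentation assigns to $n$ the least $N$ with the following property: every word of length at most $n$ in the alphabet $\mathcal X^{\pm1}\cup H$ that is trivial in $G$ is a product, in $H*F(\mathcal X)$, of at most $N$ conjugates of relators and their inverses. It is \emph{well-defined} if all its values are finite. If it is bounded by a linear function, then $G$ is \emph{hyperbolic relative to} $H$, and we call $H$ a \emph{peripheral} subgroup.
\end{defn}

A subgroup $K\le G$ is \emph{malnormal} if $K\cap g^{-1}Kg=\{1\}$ for all $g\notin K$. Peripheral subgroups of finitely presented groups are finitely presented \cite{DGO}, so the image of a Higman embedding cannot be peripheral in general. Our main result shows that it can always be a limit of peripheral subgroups.

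\begin{thm}\label{main}
Let $H$ be a finitely generated recursively presented group and let $\varepsilon>0$. There are finitely presented groups
$$G=G_0\ge G_1\ge G_2\ge\dots,$$
all containing $H$, with the following properties.
\begin{enumerate}
\item[(a)] For every $k$, the group $G$ is hyperbolic relative to $G_k$. The subgroup $G_k$ is malnormal and contains a conjugate of every finite subgroup of $G$.
\item[(b)] $\bigcap_k G_k=H$, and every element of $G$ that is conjugate into each $G_k$ is conjugate into $H$.
\item[(c)] The relative Dehn function of $G$ with respect to $H$ is well-defined and is $O(n^{2+\varepsilon})$.
\end{enumerate}
\end{thm}

The exponent $2$ cannot be lowered. Indeed, a relative Dehn function that is $o(n^2)$ makes the relative Cayley graph hyperbolic \cite{Bow1}, hence is linear \cite{RHG}, and this forces $H$ to be finitely presented. We do not know whether $\varepsilon$ can be removed.

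The same construction preserves asphericity, which strengthens the theorem of Sapir \cite{Sap}.

\begin{thm}\label{asph}
Suppose that $H$ has a finitely generated, recursively enumerable presentation whose presentation complex is aspherical. Then the group $G$ in Theorem \ref{main} can be chosen to be the fundamental group of a finite aspherical $2$-complex.
\end{thm}

Parts (a) and (b) imply that the embedding creates almost no new small subgroups.

\begin{cor}\label{sub}
In the notation of Theorem \ref{main}, every subgroup of $G$ is conjugate into $H$, infinite cyclic, infinite dihedral, or acylindrically hyperbolic. Every element that is not conjugate into $H$ has infinite cyclic centralizer.
\end{cor}

\begin{cor}\label{forb}
Let $\mathcal F$ be any class of groups, none of which is infinite cyclic, infinite dihedral, or acylindrically hyperbolic. A finitely generated group embeds in a finitely presented group with no subgroups from $\mathcal F$ if and only if it is recursively presented and has no subgroups from $\mathcal F$.
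\end{cor}

For instance, $\mathcal F$ may consist of $\Z^2$, of all Baumslag--Solitar groups, or of all amenable groups that are not virtually cyclic.

\begin{ex}
Gromov asked whether a group with a finite classifying space and no Baumslag--Solitar subgroups is hyperbolic. Italiano, Martelli and Migliorini \cite{IMM} found a counterexample, and Martelli \cite{Mar} found a CAT(0) one. Like Brady's earlier finitely presented example \cite{Br}, these are subgroups of hyperbolic groups. We can now see that no such embedding exists in general.

Take a computable sequence of distinct words $r_1,r_2,\dots$ in $a,b$, none a proper power, satisfying $C'(1/6)$. Let $I\subset\mathbb N$ be recursively enumerable but not recursive, and put $H=\langle a,b\mid r_i,\ i\in I\rangle$. This presentation is aspherical, and $r_i=1$ in $H$ exactly when $i\in I$ (see \cite[Ch.~V]{LS}). Every homomorphism from a Baumslag--Solitar group to $H$ factors through the hyperbolic group given by a finite subpresentation, so it is not injective. By Theorem \ref{asph} and Corollary \ref{sub}, \emph{there is a finite aspherical $2$-complex whose fundamental group has no Baumslag--Solitar subgroups and has unsolvable word problem.}
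\end{ex}

The proof uses $2$-complexes whose cells are indexed by the values of variables. Its geometric part is a combination theorem (Proposition \ref{erase}): if variables are forgotten on suitable small pieces of the complex, the new fundamental group is hyperbolic relative to the old one. This reduces the number of variables on each cell to an absolute constant. Consequently one finite pattern can simulate itself while its variables hold larger and larger computations.

The combination theorem is a twisted form of the reflection construction of Davis \cite{Dav}, used with Gromov's no-square condition \cite{Gro}. The idea of self-simulation comes from the fixed-point tile sets of Durand, Romashchenko and Shen \cite{DRS}. The idea of using hierarchical tilings to avoid $\Z^2$ goes back to Gromov and to Kari and Papasoglu \cite{KP}.

\section{Preliminaries}

\noindent{\bf Relative length and area.}
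Fix a finite alphabet $\A$. Throughout, $Y$ is the complex of a presentation with generators $\A$ and possibly infinitely many relators, and $o$ is its vertex. A \emph{$Y$-complex} is a connected combinatorial $2$-complex $X\supset Y$ with finitely many cells outside $Y$. Its universal cover is denoted by $\wt X$. The cells of $Y$ and their lifts are called \emph{free}.

The \emph{length} of an edge path is the number of its non-free edges. The \emph{area} of a van Kampen diagram is the number of its non-free faces, and the area of a null-homotopic loop is the least area of a diagram for it. The \emph{norm} of an integral $2$-chain is the sum of the absolute values of its coefficients on non-free faces. For real $n\ge0$, let $\delta_X(n)\in[0,\infty]$ be the supremum of the areas of null-homotopic loops of length at most $n$, and put
$$\od_X(n)=\sup\{\delta_X(n_1)+\dots+\delta_X(n_r)\ :\ n_i\ge 0,\ n_1+\dots+n_r\le n\}.$$
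For $g\in\pi_1(X,o)$, let $|g|_X$ be the least length of a loop at $o$ representing $g$. Let $\|g\|_X$ be the least length of a closed path in its free homotopy class.

A map is \emph{$C$-bounded} if it takes vertices to vertices, edges to paths of length at most $C$, faces to diagrams of area at most $C$, and each free cell to a free cell or a vertex.

\begin{defn}
A map $X\to X'$ of $Y$-complexes that is the identity on $Y$ is \emph{$C$-controlled} if the following hold.
\begin{enumerate}
\item[(C1)] It embeds $K=\pi_1X$ in $G=\pi_1X'$ as a malnormal subgroup, $G$ is hyperbolic relative to $K$, and every finite subgroup of $G$ is conjugate into $K$.
\item[(C2)] There is a $K$-equivariant $C$-bounded map $\rho\colon\wt X'\to\wt X$ that is the identity on the lift of $Y$ through the base point.
\item[(C3)] For every non-zero $2$-cycle $z$ in $\wt X'$ there is $g\in G$ with $\rho_*(gz)\ne0$.
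\item[(C4)] $\od_{X'}(n)\le C\,\od_X(Cn)+Cn$ for all $n$.
\end{enumerate}
\end{defn}

The right side of (C4) is superadditive, so it suffices to check (C4) with $\delta_{X'}$ on the left. Relative hyperbolicity is transitive \cite[Corollary 1.14]{DS}. It follows that a composition of controlled maps is controlled, with a constant depending only on the two given constants.

There are two elementary kinds of controlled maps. A \emph{bounded equivalence} is a homotopy equivalence relative to $Y$ such that the map and its homotopy inverse are bounded, and the two homotopies move vertices along paths of bounded length and edges across diagrams of bounded area. It is controlled with a constant depending only on these bounds: take for $\rho$ a lift of the inverse.

A \emph{free extension} is a map $X\to X'$ that identifies some vertices of $X$ and adds new vertices and edges. Here $G$ is the free product of $K$ and a finitely generated free group. The cover $\wt X'$ is assembled from edges and copies of $\wt X$, joined at cut points in the pattern of a tree. The nearest point retraction to the base copy sends every other cell to a vertex, and loops and cycles split into loops and cycles in the copies. Hence a free extension is $1$-controlled.

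\vspace{2mm}
\noindent{\bf Complexes without squares.}
A simplicial complex is \emph{flag-no-square} if it is flag and every cycle of length $4$ in it has a diagonal. We use the following subdivision, due to Dranishnikov \cite{Dr}. Bisect each edge. Inside each triangle $abc$ place a triangle $a'b'c'$, join $a'$ to $a$ and to the midpoints of $ab$ and $ac$, and do the same for $b'$ and $c'$. Applied to any simplicial complex of dimension at most $2$, this gives a flag-no-square complex. If we list the old vertices first, then the midpoints, and then the rest, each vertex has at most five earlier neighbours.

For a vertex $p$ of a simplicial complex, $B_p$ denotes its closed star in the barycentric subdivision. For a simplex $\sigma$ put
$$B_\sigma=\bigcap_{p\in\sigma}B_p,\qquad D_\sigma=\bigcup_{p\in\sigma}B_p .$$
The set $B_\sigma$ is a simplicial cone whose apex is the barycentre of $\sigma$. By the nerve lemma, $D_\sigma$ is contractible.

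We also use three standard theorems.
\begin{itemize}
\item A non-positively curved complex of groups is developable, and its simply connected development is CAT(0) \cite[Theorem III.$\mathcal C$.4.17]{BH}. See \cite{Cor} for the correspondence with complexes of spaces.
\item A finite-dimensional CAT(0) cube complex with flag-no-square links is hyperbolic \cite[4.2.C]{Gro}.
\item Suppose that a finitely generated group acts on a connected hyperbolic graph with trivial edge stabilizers, one orbit of vertices and finitely many orbits of edges. If each edge lies in only finitely many circuits of each length, the group is hyperbolic relative to a vertex stabilizer \cite{Bow2,Hr}.
\end{itemize}

\vspace{2mm}
\noindent{\bf Tiles.}
Let $T$ be a finite set of Wang tiles, that is, unit squares with coloured sides. One colour is called blank. An \emph{array of level $k$} is an arbitrary $2^k\times2^k$ matrix of tiles. It is \emph{valid} if adjacent sides have equal colours and the outer boundary is blank. Suppose that each tile is labelled by a letter of $\A^{\pm1}$ or by the empty word. Then $w(a)$ denotes the word read along the bottom row of an array $a$.

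\begin{lem}\label{tiles}
For every recursively enumerable set $\R$ of non-empty words in $\A^{\pm1}$, there is a labelled set of $2^d$ tiles, for some $d\ge1$, such that $w$ is a bijection from the set of valid arrays of positive level onto $\R$.
\end{lem}

\begin{proof}
Take a deterministic Turing machine that starts on an empty half-infinite tape and enumerates $\R$ without repetition. It enters a special state once for each word of $\R$, with that word on an output track. Encode successive configurations by successive rows, from top to bottom, in the usual way \cite{Rob}. Allow the computation to freeze in the special state, after which the rows are copied. A second layer of tiles draws the two diagonals and so locates the middle of the array. We require freezing to occur in the lower half.

A word produced in row $t\ge2$ then comes from exactly one valid array, whose level $k$ satisfies $2^{k-1}<t\le2^k$. Finally, add tiles that match nothing to make their number a power of $2$.
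\end{proof}

\section{Complexes with variables}

\begin{defn}
A \emph{scheme} $S$ consists of the following data.
\begin{enumerate}
\item A finite $2$-complex with polygonal faces, with a distinguished vertex $o$ and a distinguished loop edge $E$ at $o$.
\item For each cell $c$, a finite set $V(c)$ of \emph{variables}, each of one of two sorts, \emph{array} or \emph{name}. We require $V(o)=\emptyset$ and $|V(E)|\le4$.
\item A sort-preserving injection $V(x)\to V(e)$ for each end $x$ of an edge $e$, and $V(e)\to V(f)$ for each side $e$ of a face $f$. The two compositions at each corner of a face must agree. We write these injections as inclusions.
\item For each face $f$, a finite list of \emph{constraints}. These are formal expressions $\mathsf R(v_1,\dots,v_r)$, where $\mathsf R$ is a symbol, $r\le5$ and $v_i\in V(f)$.
\end{enumerate}
The \emph{width} of $S$ is $\max_c|V(c)|$.
\end{defn}

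An \emph{interpretation} specifies a complex $Y$, a set of values $(\Z/2)^d$ with $d\ge1$ for each sort, and a relation for each symbol. It also specifies a word $w(u)$ in $\A^{\pm1}$ for each assignment $u$ of values to $V(E)$.

Given an interpretation, form the complex whose cells are the pairs $(c,u)$, where $u$ is an assignment of values to $V(c)$ that satisfies the constraints of $c$. (Vertices and edges have no constraints.) Cells are attached by restricting assignments, and $\pi(c,u)=c$ defines a projection to $S$. Now glue this complex to $Y$ at $o$, replacing each loop $(E,u)$ by the path $w(u)$. The result is the \emph{realization} $X(S)$.

We write $S\leadsto S'$ if there is a constant $C$ such that, for every interpretation in which $X(S)$ is connected, there is a $C$-controlled map $X(S)\to X(S')$. It is essential that \emph{$C$ does not depend on the interpretation}. For example, subdivide $S$ without subdividing $E$, and give each new cell the variables of the old cell containing its interior. New faces inherit constraints in the same way. This gives a bounded equivalence of realizations, with bounds depending only on the subdivision.

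\begin{lem}\label{prep}
For every scheme $S$ there is a scheme $S'$ of the same width such that $S\leadsto S'$ and the following hold.
\begin{enumerate}
\item $|V(c)\setminus V(x)|\le5$ for every cell $c$ of $S'$ and every vertex $x$ of $c$.
\item The faces of $S'$ that have constraints are pairwise disjoint embedded triangles, with one constraint each.
\end{enumerate}
\end{lem}

\begin{proof}
Let $e\ne E$ be an edge from $x$ to $y$, with $V(e)=\{v_1,\dots,v_r\}$. Replace it by a path of $2r+1$ edges. Its vertices carry the sets $V(x)\cup\{v_1,\dots,v_i\}$ for $i=0,\dots,r$, followed by the sets $V(y)\cup\{v_1,\dots,v_i\}$ for $i=r,\dots,0$. Each edge carries the union of the sets at its ends.

Next let $f$ be a face, with $V(f)=\{v_1,\dots,v_r\}$. Replace it by a collar $\partial f\times[0,r]$ and a central disc. For a cell $c$ of the subdivided polygon $\partial f$, the cells $c\times\{i\}$ and $c\times[i-1,i]$ carry $V(c)\cup\{v_1,\dots,v_i\}$. All cells of the central disc carry $V(f)$. Triangulate this disc and put the constraints of $f$ on disjoint interior triangles, one on each. Both conditions now hold.

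In $X(S')$, the preimage of each collar deformation retracts to its outer boundary, since moving outwards only drops variables. The preimage of a subdivided edge $e$ consists of middle edges, one for each $(e,u)$, and trees of depth $r$ rooted at old vertices. Collapse the collars and these trees. What remains is the $1$-skeleton of $X(S)$, the faces of $Y$, and one copy of the central disc of $f$ for every assignment $u$ on $V(f)$.

If $u$ satisfies all constraints, this copy is the face $(f,u)$. Otherwise it has at least one hole, and it collapses to a graph relative to its outer boundary. Thus $X(S')$ is homotopy equivalent to a free extension of $X(S)$. On each cell, the maps and homotopies involved follow one of finitely many patterns determined by $S'$. So the equivalence is bounded independently of the interpretation.
\end{proof}

The no-square condition will enter our estimates through the next lemma.

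\begin{lem}\label{convex}
Let $\Lambda$ be a flag-no-square complex of dimension at most $2$. In the $1$-skeleton of its barycentric subdivision, give weights $10$, $9$ and $20$ to the edges joining, respectively, a vertex to an edge, an edge to a triangle, and a vertex to a triangle of $\Lambda$. Then any two vertices of $D_\sigma$ are at weighted distance at most $60$, and every weighted geodesic between them lies in $D_\sigma$.
\end{lem}

\begin{proof}
The complex $D_\sigma$ is the full subcomplex spanned by the simplices that meet $\sigma$. The distance bound is clear. Geodesics avoid edges of weight $20$, so each step adds or deletes one vertex of a simplex.

Suppose that $\tau_0,\dots,\tau_s$, with $s\ge2$, is a geodesic with only its ends in $D_\sigma$. Then $\tau_0=\tau_1\cup\{a\}$ and $\tau_s=\tau_{s-1}\cup\{b\}$ for some $a,b\in\sigma$. Put $h=|\tau_1\mathbin{\triangle}\tau_{s-1}|$, so that $h\le 4$ and $s\ge h+2$.

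As $\Lambda$ is flag, there is another path from $\tau_0$ to $\tau_s$: delete $\tau_1\setminus\tau_{s-1}$, then add $b$ and delete $a$ if $a\ne b$, and then add $\tau_{s-1}\setminus\tau_1$. It has $h$ steps if $a=b$, and $h+2$ steps otherwise. Since $10j<9(j+1)$ for $j\le6$, it cannot have fewer steps than the geodesic. Therefore $a\ne b$ and $s=h+2$. So between $\tau_1$ and $\tau_{s-1}$ the geodesic only deletes vertices of $\tau_1\setminus\tau_{s-1}$ and adds vertices of $\tau_{s-1}\setminus\tau_1$.

Every vertex that occurs in this part is adjacent to $a$ or to $b$. Those not adjacent to $b$ are only deleted, and those not adjacent to $a$ are only added. No $\tau_i$ contains one of each kind, since together with $a$ and $b$ they would form a square without a diagonal. Consecutive simplices are nested. Hence some $\tau_j$, $1\le j\le s-1$, contains neither kind, and
$$\tau_1\cup\{a\},\ \dots,\ \tau_j\cup\{a\},\ \tau_j\cup\{a,b\},\ \tau_j\cup\{b\},\ \dots,\ \tau_{s-1}\cup\{b\}$$
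is a path of $s$ steps, all of weight $9$. But $\tau_j$ is a single vertex, so the geodesic has a step of weight $10$. This is a contradiction.
\end{proof}

We come to the combination theorem. Let $\Delta$ be a simplicial subcomplex of a scheme $S$, not containing $o$. Suppose that for every vertex $p$ of $\Delta$ we have chosen $z_p\in V(p)$ so that
\begin{enumerate}
\item[(i)] $z_p$ and $z_q$ are distinct in $V(pq)$ for every edge $pq$ of $\Delta$;
\item[(ii)] $z_p$ occurs in no constraint of a triangle of $\Delta$ containing $p$.
\end{enumerate}
Subdivide $\Delta$ barycentrically and, for each $p$, delete $z_p$ from all cells of $B_p$. This gives a new scheme $S'$, which we say is obtained by \emph{erasing}.

\begin{prop}\label{erase}
If $\Lambda=\pi^{-1}(\Delta)$ is a flag-no-square simplicial complex in every interpretation, then $S\leadsto S'$.
\end{prop}

\begin{proof}
Let $X$ be the realization after the barycentric subdivision and before the deletion. Put $X'=X(S')$, $K=\pi_1X$ and $G=\pi_1X'$. The preimage $\wt\Lambda$ of $\Lambda$ in $\wt X$ covers $\Lambda$, so it is locally finite and flag-no-square.

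\smallskip
\emph{Step 1. A cube complex.}
A \emph{bit} is a pair $j=(p,i)$, where $p$ is a vertex of $\Delta$ and $i$ is a coordinate in the set of values of $z_p$. By (ii), switching this coordinate is an involution of $\pi^{-1}(B_p)$. These involutions commute on their common domains, and $X'$ is the quotient of $X$ by all of them.

Let $J$ be a set of bits whose underlying vertices span a simplex $\sigma$ of $\Delta$. Put $X_J=\pi^{-1}(B_\sigma)$, and put $X_\emptyset=X$. The group $(\Z/2)^J$ acts on $X_J$ by switching bits and on $[0,1]^J$ by reflections. Let $\widehat X$ be the union of the spaces
$$\big(X_J\times[0,1]^J\big)\big/(\Z/2)^J,$$
where the face on which the $j$-th coordinate vanishes is attached by the inclusion $X_J\subset X_{J\setminus\{j\}}$. The fibres of the natural map $\widehat X\to X'$ are cubes, so this map is a homotopy equivalence.

For $J\ne\emptyset$, the components of $X_J$ are the cones $B_\tau$, where $\tau$ is a simplex of $\Lambda$ over $\sigma$. By (i), the group $(\Z/2)^J$ permutes them freely. Thus $\widehat X$ is a complex of spaces over a finite cube complex with one vertex. The vertex space is $X$, and the spaces over all other cubes are contractible.

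In the associated complex of groups, the link of the vertex in its local development has one simplex for each pair $(J,\tau)$, where $\tau$ is a simplex of $\wt\Lambda$ over $\sigma$. In other words, this link is obtained from $\wt\Lambda$ by replacing each vertex with a simplex on its bits. It is locally finite and flag-no-square. Hence the complex of groups is developable, and $G$ acts on a hyperbolic CAT(0) cube complex $Q$. The action is transitive on vertices, $K$ is the stabilizer of a vertex $q_0$, and cubes of positive dimension have trivial stabilizers.

Passing to the universal cover of $\widehat X$ and collapsing the fibres, we see that $\wt X'$ is a union of embedded copies $\wt X_q$ of $\wt X$, indexed by the vertices $q$ of $Q$. We call them \emph{sheets} and identify $\wt X$ with $\wt X_{q_0}$. The sheets containing a given cell $c$ form the vertex set of a cube $Q(c)$. At any of its vertices, this cube is spanned by the bits of all stars $B_p$ of that sheet which contain $c$. If $c'$ is a face of $c$, then $Q(c')\supset Q(c)$.

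For $q\ne q_0$, the edges at $q_0$ whose hyperplanes separate $q_0$ from $q$ span a cube. They therefore determine a simplex $\sigma(q)$ of $\wt\Lambda$.

\smallskip
\emph{Step 2. Condition (C1).}
Each edge of $Q$ lies in finitely many squares. A circuit of length $n$ bounds a diagram with at most $n^2$ squares, and this diagram is a topological disc because the circuit is embedded. Hence each edge lies in finitely many circuits of length $n$, and $G$ is hyperbolic relative to $K$.

An element of $K$ that fixes a vertex $q\ne q_0$ preserves $\sigma(q)$, so it is trivial. Thus $K$ is malnormal. A finite subgroup of $G$ fixes a point of $Q$, so it is trivial or fixes a vertex.

\smallskip
\emph{Step 3. Condition (C2).}
For a cell $c$ with $Q(c)\ne\{q_0\}$, let $q$ be the vertex of $Q(c)$ farthest from $q_0$, and put $B(c)=B_{\sigma(q)}\subset\wt X$. Any hyperplane that separates $q_0$ from some vertex of $Q(c)$ separates it from $q$. Hence $B(c')\subset B(c)$ whenever $c'$ is a face of $c$. Also $c\subset B(c)$ if $c$ lies in $\wt X$.

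Let $\rho$ be the identity on $\wt X$. Send any other vertex $c$ to the apex of $B(c)$. Send any other edge or face $c$ to the cone, from the apex of $B(c)$, over the image of its boundary. This map is $K$-equivariant. Edges go to paths of length at most $2$, and faces go to diagrams of area at most twice their perimeter. Since $Y$ misses $\Lambda$, each lift of $Y$ in another sheet goes to a single vertex. This proves (C2). Note also that
\begin{equation}\label{cone}
\rho(\wt X_q)\subset B_{\sigma(q)}\qquad\text{for } q\ne q_0.
\end{equation}

\smallskip
\emph{Step 4. Condition (C3).}
Call the vertex of $Q(c)$ nearest to $q_0$ the \emph{home} of $c$. For $q\ne q_0$, the edges at $q$ pointing towards $q_0$ span a cube, and so determine a simplex $\tau$ in the copy of $\wt\Lambda$ in $\wt X_q$. The cells of $\wt X_q$ whose home is not $q$ form the subcomplex $D_q=D_\tau$.

Add the sheets in order of their distance from $q_0$. Each new sheet $\wt X_q$ meets the union of the earlier ones in the contractible set $D_q$. So $H_2(\wt X')=\bigoplus_qH_2(\wt X_q)$. By (\ref{cone}), the map $\rho_*$ is the projection to the summand of $q_0$. As $G$ is transitive on sheets, (C3) follows.

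\smallskip
\emph{Step 5. Condition (C4).}
Give the edges lying over $\Delta$ the weights of Lemma \ref{convex}, the free edges weight $0$, and all other edges weight $100$. A path in a sheet that starts in $\wt\Lambda$ and leaves it has weight at least $100$. So the conclusion of Lemma \ref{convex} holds for $D_q$ in the whole sheet $\wt X_q$.

Let $\gamma$ be a loop in $\wt X'$ that does not lie in one sheet. Among the homes of its cells, choose $q$ farthest from $q_0$. The cube of an edge is a face of the cube of either endpoint. Hence, if a vertex of $\gamma$ has home $q$, so do both adjacent edges of $\gamma$. It follows that $\gamma$ has a subpath in $\wt X_q$ that has its ends in $D_q$ but does not lie in $D_q$.

Let $\lambda$ be the weight of this subpath. Replace it by a geodesic in $D_q$, of weight $\lambda'\le\min\{60,\lambda-1\}$. This splits off a loop in one sheet, of weight $\lambda+\lambda'\le121(\lambda-\lambda')$, and lowers the weight of $\gamma$ by $\lambda-\lambda'$. Repeating, we cut a loop of length $n$ into loops in sheets of total weight at most $12100\,n$. Therefore $\delta_{X'}(n)\le\od_X(12100\,n)$.
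\end{proof}

\begin{cor}\label{reduce}
For every scheme $S$ there is a scheme $S'$ of width at most $15$, with at most one constraint on each face, such that $S\leadsto S'$. It has the same loop $E$ and uses the same symbols.
\end{cor}

\begin{proof}
Apply Lemma \ref{prep}, and suppose that the width is $n\ge16$. Let $\Sigma$ be the union of the closed cells that have $n$ variables. Every cell of $\Sigma$ has at least $11$ variables, so $o\notin\Sigma$. Subdivide $\Sigma$ barycentrically twice, which makes both $\Sigma$ and $\pi^{-1}(\Sigma)$ simplicial. Let $\Delta$ be the Dranishnikov subdivision of the result. Then $\pi^{-1}(\Delta)$ is also a Dranishnikov subdivision, so it is flag-no-square.

Choose the variables $z_p$ one at a time, in an order in which each vertex has at most five earlier neighbours. Condition (i) excludes at most five variables. So does condition (ii), since the constrained triangles of Lemma \ref{prep} are disjoint. Thus a choice is always possible. The stars $B_p$ cover $\Delta$, so erasing lowers the width. Repeat until the width is at most $15$.
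\end{proof}

\section{A scheme that simulates itself}

We first construct some schemes as formal objects, and only afterwards complete their interpretation.

\vspace{2mm}
\noindent{\bf The scheme $U$.}
The following eight symbols are called \emph{standard}. The first seven have array arguments and, at any level, the meanings indicated.
\begin{itemize}
\item $\mathsf{In}(a)$: adjacent tiles inside $a$ match.
\item $\mathsf{Hor}(a,b)$: the right side of $a$ matches the left side of $b$.
\item $\mathsf{Ver}(a,b)$: the bottom of $a$ matches the top of $b$.
\item $\mathsf{Bl}_i(a)$, for $i=1,\dots,4$: the $i$-th side of $a$ is blank.
\item $\mathsf D$, with five name arguments. It is interpreted below.
\end{itemize}

A \emph{numbered set} is a set $\{1,\dots,r\}$, $0\le r\le19$, with a sort assigned to each element. The vertices of $U$ are the numbered sets, and $o$ is the empty one. There is one oriented edge for each choice of two vertices, a numbered set, and sort-preserving injections of the two vertices into it. There is also an additional loop $E$ at $o$, with one array variable. There is one triangular face $\tau$ for each choice of
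\begin{itemize}
\item a closed path of length $3$ in this graph;
\item a numbered set whose elements $1,2,3,4$ exist and are names;
\item sort-preserving injections into it from the three sides, agreeing at the corners;
\item at most one constraint with a standard symbol.
\end{itemize}
Finally, each face $\tau$ gets a further constraint $\mathsf N_\tau(1,2,3,4)$ with its own new symbol.

The scheme $U$ is finite. All its realizations are connected, since each vertex $x$ is joined to $o$ by an edge carrying exactly the variables of $x$.

\vspace{2mm}
\noindent{\bf The schemes $S_m$.}
Replace each array variable of $U$ by four variables, which stand for its quarters. Each of the seven array relations at level $k+1$ is a conjunction of such relations between the quarters at level $k$, and this conjunction does not depend on $k$. Replace each array constraint by the corresponding list. The loop $E$ now has four variables, which together describe an array $a$, and we use $w(a)$ as its word. Attach a monogon along $E$, with the same four variables and with constraints saying that $a$ is valid. Call this scheme $S_0$.

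Apply Corollary \ref{reduce} to $S_0$. Subdivide the result barycentrically twice, this time including $E$, which becomes a cycle $\eta$ of length $4$. Add a new distinguished loop $E$ with one array variable $b$ and word $w(b)$. Attach a polygon $P$ with boundary $\eta(EE)^{-1}$, carrying the four variables of $\eta$. Its two sides $E$ carry the lower left and the lower right quarter. Call this scheme $S_1$.

The word of an array is the product of the words of its two lower quarters. So on realizations we have merely subdivided, and replaced the identification of each old loop with its word by a disc between them. This is a bounded equivalence. Consequently there is an absolute constant $C$ such that, at every level and however the names and the remaining symbols are interpreted,
\begin{equation}\label{S01}
\text{there is a $C$-controlled map } X(S_0)\to X(S_1).
\end{equation}

Now let $m$ be a positive multiple of $10$. Cut each edge of $S_1$ other than $E$ into $m$ edges, and each triangle into $m^2$ triangles in the standard way. Triangulate $P$ by coning from an interior point. This gives a scheme $S_m$. Every face of $S_1$ has been cut into at least $m$ and at most $m^2$ triangles.

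\begin{lem}\label{subdiv}
There is a constant $C_m$, depending only on $m$, such that the following hold in every interpretation.
\begin{enumerate}
\item A loop in $Y$ of area $\alpha$ in $X(S_m)$ has area at most $\alpha/m$ in $X(S_1)$.
\item A closed path of length $n$ in $X(S_m)$ is freely homotopic to a closed path of length at most $120n/m$ in $X(S_1)$, by a homotopy of area at most $C_mn$ in $X(S_m)$. If the path is based at $o$, the homotopy can be based at $o$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take a diagram of area $\alpha$. In each non-free face of $X(S_1)$ choose a small triangle that the diagram uses least often. Stretch it over the whole face, pushing the other triangles into the boundary.

(2) Let $Y^+$ be the union of $Y$ and the closed faces over $P$. Send each vertex of $X(S_m)$ to a vertex of $X(S_1)$ at which its barycentric coordinate is largest, and send the cone points of the polygons to $o$. An edge outside the interiors of the polygons then goes to an edge or a vertex. Send the radial edges of a polygon to paths in the corresponding lift of $\eta$. This moves each non-free edge across an area bounded in terms of $m$, and fixes $Y$.

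If $n>m/10$, cut the given path into at most $20n/m$ blocks of length at most $m/10$. Outside $Y^+$, barycentric coordinates change by at most $1/m$ along an edge, and the largest coordinate is always at least $1/3$. Hence a block that misses $Y^+$ is sent into one simplex, where it can be shortened to at most one edge. A block that meets $Y^+$ is sent into $Y^+$, because $\pi^{-1}(\eta)$ is a full subcomplex. After removing backtracks and pushing whole lifts of $\eta$ across the polygons, we are left with at most three non-free edges at each end. These operations cost a bounded area per edge, and the total length is at most $120n/m$.

If $n\le m/10$, the whole closed path is one block. It is sent into a simplex or into $Y^+$, so it can be contracted to a vertex or pushed into $Y$. Its length then becomes $0$.
\end{proof}

\noindent{\bf The interpretation.}
Orient the edges of $S_m$, and choose a starting corner and an orientation for each face. Give each face $t$ four new name variables $\nu_0,\dots,\nu_3$. Give each edge other than $E$ one new name variable, which is included as $\nu_i$ in any face of which the edge is the $i$-th side. If $t$ has a constraint $\mathsf N_\sigma(v_0,\dots,v_3)$, replace it by $\mathsf D(\nu_0,v_0,\dots,v_3)$. Number the variables of each cell, starting with the new ones.

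Each cell now has at most $19$ variables, and each face has at most one constraint, which is standard. So each cell $c$ of $S_m$ determines a cell $\theta(c)$ of $U$, where we put $\theta(E)=E$.

Let the set of values of the name variables be a set of size $2^d$ containing all edges and faces of $S_m$. Interpret the remaining symbols as follows, in this order.
\begin{itemize}
\item $\mathsf N_\tau(t,e_1,e_2,e_3)$ holds if $t$ is a face of $S_m$ with sides $e_1,e_2,e_3$ and $\theta(t)=\tau$.
\item $\mathsf D(t,b_0,\dots,b_3)$ holds if $t$ is a face of $S_m$ whose original constraint has a symbol $\mathsf N_\sigma$, and $\mathsf N_\sigma(b_0,\dots,b_3)$ holds.
\end{itemize}

Fix a tile set as in Lemma \ref{tiles}. In the \emph{interpretation of level $k$}, array variables range over all arrays of level $k$. Let $X_k(Y)$ and $Z_k(Y)$ be the realizations of $U$ and of $S_0$ at level $k$. By the construction of $S_0$,
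\begin{equation}\label{Z}
\begin{gathered}
Z_k(Y)\text{ is }X_{k+1}(Y)\text{ with a face attached along }w(a)\\
\text{for each valid array $a$ of level }k+1.
\end{gathered}
\end{equation}

\begin{lem}\label{self}
At every level $k$, the complex $X_k(Y)$ is a free extension of $X(S_m)$.
\end{lem}

\begin{proof}
Map $(c,u)$ to $(\theta(c),u^+)$, where $u^+$ extends $u$ as follows. The new variable of an edge $e$ has value $e$. The new variables of a face $t$ with sides $e_1,e_2,e_3$ have values $t,e_1,e_2,e_3$. This respects the attaching maps and is the identity on $Y$.

On a face $t$, the assignment $u^+$ always satisfies $\mathsf N_{\theta(t)}$. By the definition of $\mathsf D$, it satisfies the standard constraint of $\theta(t)$ exactly when $u$ satisfies the original constraint of $t$. So the map is well defined. It is injective on edges and faces, because the value of the first variable recovers $c$.

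Conversely, let $(\tau,v)$ be a non-free face of $X_k(Y)$. The constraint $\mathsf N_\tau$ says that the first four values of $v$ are a face $t$ with $\theta(t)=\tau$ and its three sides. Thus $v=u^+$ for some $u$, and $(\tau,v)$ is the image of $(t,u)$. So the map is bijective on faces.
\end{proof}

The next statement collects what we need. Its point is that $C_0$ does not depend on $m$, although the set of names does.

\begin{prop}\label{step}
There is an absolute constant $C_0\ge1$ such that for all $m$, $k$ and $Y$ there is a map from $Z=Z_k(Y)$ to $X=X_k(Y)$ which is the identity on $Y$, satisfies {\rm (C1)}, and has the following properties.
\begin{enumerate}
\item $|g|_Z\le C_0|g|_X/m$ and $\|g\|_Z\le C_0\|g\|_X/m$ for all $g\in\pi_1Z$.
\item A loop in $Y$ of area $\alpha$ in $X$ has area at most $C_0\alpha/m$ in $Z$.
\item If $\wt X$ has a non-zero $2$-cycle of norm $\alpha$, then $\wt Z$ has a non-zero $2$-cycle of norm at most $C_0\alpha/m$.
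\item $\od_X(n)\le C_0m^2\,\od_Z(C_0n/m)+C_1n$, where $C_1$ depends only on $m$.
\end{enumerate}
\end{prop}

\begin{proof}
Compose the maps $Z\to X(S_1)\to X(S_m)\to X$. The first is $C$-controlled by (\ref{S01}), the second is a subdivision, and the third is $1$-controlled by Lemma \ref{self}. This gives (C1).

Under a $C$-controlled map, each of $|g|$, $\|g\|$ and the area of a loop in $Y$ is at most $C$ times larger in the source than in the target. This follows from (C2), using equivariance for $|g|$ and $\|g\|$. Together with Lemma \ref{subdiv}, it gives (1) and (2).

A $2$-cycle in a subdivision is the subdivision of a $2$-cycle, and our subdivision multiplies norms by at least $m$. So (3) follows from (C2) and (C3). Finally, Lemma \ref{subdiv} gives
$$\od_{X(S_m)}(n)\le m^2\,\od_{X(S_1)}(120n/m)+C_mn,$$
and (4) follows from (C4).
\end{proof}

\section{Proofs of the main results}

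Let $H=\langle\A\mid\R\rangle$, where $\R$ is a recursively enumerable set of non-empty words, and take the tiles of Lemma \ref{tiles}. Let $Y_\infty$ be the presentation complex. Let $Y_k\subset Y_\infty$ consist of all edges and of the faces that come from valid arrays of levels $1,\dots,k$. Choose a multiple $m$ of $10$ so large that
\begin{equation}\label{m}
\frac{C_0}{m}\le\frac12
\qquad\text{and}\qquad
\beta=\frac{\log (C_0^2m)}{\log (m/C_0)}\le1+\varepsilon .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Put $X_k=X_k(Y_\infty)$ and $G_k=\pi_1X_k$.

By (\ref{Z}), the complexes $Z_k(Y_k)$ and $X_{k+1}(Y_{k+1})$ coincide. So Proposition \ref{step} gives maps $X_j(Y_j)\to X_k(Y_k)$, for all $j\ge k$, that fix the loops of $\A$. Every word of $\R$ is therefore null-homotopic in the finite complex $X_k(Y_k)$. Hence $G_k=\pi_1X_k(Y_k)$ is finitely presented.

The complex $Z_k(Y_\infty)$ is $X_{k+1}$ with second copies of some free faces attached. These change neither the fundamental group, nor lengths, nor areas of loops. Thus Proposition \ref{step} gives an embedding $G_{k+1}\le G_k$ that satisfies (C1) and is compatible with the natural homomorphisms from $H$. Part (a) follows by transitivity.

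We next show that $H\to G_0$ is injective. Suppose that a loop in $Y_\infty$ has area $\alpha$ in $X_0$. By Proposition \ref{step}(2) and (\ref{m}), its area in $X_k$ is at most $2^{-k}\alpha$, and hence is zero for large $k$. The loop is then null-homotopic in the union of $Y_\infty$ and the $1$-skeleton of $X_k$. The fundamental group of this union is the free product of $H$ and a free group, so the loop is trivial in $H$.

To prove (b), let $g\in\bigcap_kG_k$. By Proposition \ref{step}(1), $|g|_{X_k}\le2^{-k}|g|_{X_0}$. For large $k$ the element $g$ is thus represented by a loop in $Y_\infty$, so $g\in H$.

Now suppose that $g\ne1$ is conjugate to some $g_k\in G_k$ for each $k$. Since $G_k$ is malnormal in $G$, the elements $g_k$ and $g_{k+1}$ are conjugate in $G_k$. Therefore
$$\|g_{k+1}\|_{X_{k+1}}\le\tfrac12\|g_{k+1}\|_{X_k}=\tfrac12\|g_k\|_{X_k}.$$
For large $k$ we get $\|g_k\|_{X_k}=0$, so $g_k$ is conjugate into $H$.

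It remains to prove (c). Since $H$ embeds in $G_k$, we have $\od_{X_k}(t)=0$ for all $k$ and all $t<1$. Given $n\ge1$, let $J$ be the integer part of $\log n/\log(m/C_0)$, so that $(C_0/m)^{J+1}n<1$. Applying Proposition \ref{step}(4) $J+1$ times, we obtain
$$\od_{X_0}(n)\le C_1n\sum_{j=0}^{J}(C_0^2m)^j\le2C_1n^{1+\beta}\le2C_1n^{2+\varepsilon}.$$
Collapsing a maximal tree in $X_0$ gives a finite relative presentation of $G$ with respect to $H$, whose relators are the non-free faces. A word of length $n$ over this presentation is represented by a loop of length $O(n)$ in $X_0$. So the last inequality bounds the relative Dehn function.
\end{proof}

\begin{proof}[Proof of Theorem \ref{asph}]
Suppose that $Y_\infty$ is aspherical. We claim that the finite complex $X_0(Y_0)$, whose fundamental group is $G$, is aspherical too. Otherwise its universal cover has a non-zero $2$-cycle, say of norm $\alpha$.

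The identification of $Z_k(Y_k)$ with $X_{k+1}(Y_{k+1})$ makes more faces free, so it does not increase norms. By Proposition \ref{step}(3), the universal cover of $X_k(Y_k)$ has a non-zero $2$-cycle of norm at most $2^{-k}\alpha$. For large $k$, this cycle consists of free faces.

The universal cover of $X_k(Y_k)$ is a subcomplex of $\wt X_k$. So we have a non-zero $2$-cycle in the preimage of $Y_\infty$ in $\wt X_k$. As $H$ embeds in $G_k$, this preimage is a disjoint union of copies of the contractible $2$-complex $\wt Y_\infty$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{sub} and \ref{forb}]
Let $L\le G$ be non-trivial. Suppose first that $L$ is conjugate into every $G_k$. By (b), after conjugating we may assume that $L\cap H\ne\{1\}$. Malnormality then gives $L\le G_k$ for all $k$, so $L\le H$.

Otherwise $L$ is not conjugate into some $G_k$, and $L$ is infinite by (a). An infinite subgroup of a relatively hyperbolic group that is not conjugate into a peripheral subgroup contains a loxodromic element \cite{Tuk,Bow2}. It is then virtually cyclic or acylindrically hyperbolic \cite{AH}. A finite normal subgroup of $L$ is conjugate into $G_k$, so it is trivial by malnormality. Thus if $L$ is virtually cyclic, it is infinite cyclic or infinite dihedral.

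In particular, an element that is not conjugate into $H$ has infinite order. Its centralizer has infinite centre, so it is neither infinite dihedral nor acylindrically hyperbolic \cite{AH}. Hence it is infinite cyclic. This proves Corollary \ref{sub}.

The ``if'' part of Corollary \ref{forb} follows at once. The converse holds because finitely generated subgroups of finitely presented groups are recursively presented.
\end{proof}

\end{document}
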